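\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title{A dimension-free saving for halving hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\begin{abstract}
Let $P$ be a set of $n$ points in general position in $d$-space. We prove that $P$ spans $O(n^{d-1/3+\eps})$ halving hyperplanes, for any fixed $d$ and $\eps>0$. In earlier bounds, the saving in the exponent tended to zero as $d$ grew. The new bound improves on them in every dimension $d\geq 4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be an $n$-element set in $\R^d$ with no $d+1$ points on a hyperplane. A hyperplane through $d$ points of $P$ is called a {\it $k$-facet} if one of its open sides contains exactly $k$ points of $P$. For $k=\lfloor (n-d)/2\rfloor$, it is called {\it halving}. The problem of estimating the number of halving hyperplanes goes back to Lov\'asz [L71]. The trivial upper bound is $O(n^d)$, and T\'oth [T01] constructed sets with $n^{d-1}e^{\Omega(\sqrt{\log n})}$ halving hyperplanes.

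The known upper bounds have the form $O(n^{d-c_d})$. Dey [D98] obtained $c_2=2/3$, which was recently improved by an unspecified amount [O26]. One can take $c_3=1/2$ [SST01] and $c_4=1/18$ [Sh11]. For general $d$, B\'ar\'any, F\"uredi, and Lov\'asz [BFL90] reduced the problem to finding a point common to many members of a family of simplices. Their question on multicolored simplices was settled by \v Zivaljevi\'c and Vre\'cica [ZV92], and this led to $c_d=(4d-3)^{-d}$ [ABFK92], as well as to Pach's selection theorem [P98]. Developing the selection method further, Rubin [R24] reached $c_d$ of order $d^{-5}$. Even for dense point sets, the saving obtained in [EVW97] tends to zero with $1/d$.

Here we show that the saving can be made independent of the dimension.

\medskip
{\bf Theorem.} {\it For every $d\geq 2$ and $\eps>0$ there is a constant $C$ such that, for every $k$, any set of $n$ points in general position in $\R^d$ has at most $Cn^{d-1/3+\eps}$ $k$-facets.}
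\medskip

This is new for all $d\geq4$. For $d\leq 3$ the earlier bounds are stronger, and there is no reason to expect $1/3$ to be optimal.

We work in the dual arrangement, where the $k$-facets become vertices of a given level. Each vertex carries the cone spanned by the normals of its hyperplanes. By Lov\'asz's lemma (Theorem 2.1), these cones cannot overlap much. We assume that a saving $c<1/3$ is known, and increase it. With the zone theorem and random sampling (Theorems 2.2--2.4), the assumption yields a tree of nested simplices covering the level, in which a polynomially small proportion of the simplices may be ignored at any scale. Two further results, a count of hyperplanes that come close without meeting (Theorem 2.5) and a statement about oriented matroids (Theorem 2.6), are then combined with induction on $d$. They show that near a typical point of the level, the cones of the nearby vertices cover the whole convex hull of the nearby normals. Finally, we prove that these convex hulls overlap too much.

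Section 2 contains the auxiliary results. The first four are known or are variants of known results. The Theorem is proved in Section 3, which ends with its consequences for consecutive levels and for $k$-sets.

\section{Auxiliary results}

An {\em arrangement} is a finite set $H$ of affine functions on $\R^d$ such that any $d$ of the gradients $\nabla h$ are linearly independent, and no $d+1$ of the functions have a common zero. A function and the hyperplane where it vanishes are denoted by the same letter. For $T\subseteq H$, let $[T]$ be the intersection of the hyperplanes in $T$, let $\nabla T$ be the set of their gradients, and let $\cone T$ be the convex cone generated by $\nabla T$. If $|T|=d$, then $[T]$ is a {\em vertex} and $\cone T$ is {\em its cone}. We write $T+x$ for $T\cup\{x\}$. The arrangement is {\em acyclic} if there is a vector $\xi$ with $\nabla h\cdot\xi>0$ for all $h\in H$.

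The {\em level} $F(u)$ of a point $u$ is the number of $h\in H$ with $h(u)>0$. The {\em distance} between two points is the number of $h\in H$ whose signs ($+$, $0$, or $-$) at these points differ. Let $H(\sigma)$ be the set of hyperplanes that meet $\sigma$. If $\sigma$ is convex, then its diameter is at most $|H(\sigma)|$, and on $\sigma$ the levels in $H$ and in $H(\sigma)$ differ by a constant. A $d$-simplex is {\em generic} if its facet hyperplanes together with $H$ form an arrangement.

Throughout, $d$ is fixed and $|H|\leq n$. The notation $X\lesssim Y$ means that $X\leq C_\eps n^\eps Y$ for every $\eps>0$. We begin with a dual form of Lov\'asz's lemma.

\begin{theorem}
{\rm [L71], [BFL90]} Let $H$ be acyclic and $p\in H$. For every $k$, there are $O(n^{d-1})$ vertices of level $k$ whose cones contain $\nabla p$.
\end{theorem}

\noindent{\bf Proof:} At most $n^{d-1}$ vertices lie on $p$. The cones of the other vertices in question contain a generic vector $q$ close to $\nabla p$. Move $q$ along a generic segment to a vector close to $-\xi$, which lies in no cone. The number of vertices of level $k$ whose cones contain $q$ changes only when $q$ crosses $\cone B$ for some $(d-1)$-set $B$, and this happens at most once for each $B$. Up to sign, the change is the number of vertices on the line $[B]$ where $F$ rises from $k$ to $k+1$, minus the number where it falls from $k+1$ to $k$. The two kinds alternate, so the change is at most 1. \qed

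\medskip
The next statement is the zone theorem, combined with the sampling argument of Clarkson and Shor.

\begin{theorem}
{\rm [ESS93], [CS89]} For any hyperplane $g$ and any $m\geq1$, there are $O(mn^{d-1})$ vertices at distance at most $m$ from $g$.
\end{theorem}

We need random samples and cuttings (see [CS89], [M02]) in the following forms.

\begin{theorem}
Let $w\geq1$, and let $n^{O(1)}$ uniform hypergraphs on subsets of $H$ be given, with edges of size at most $d$. There is a set $R\subseteq H$ with the following properties. If one of the hypergraphs is $j$-uniform and has $e$ edges on $\lesssim Mw$ elements, where $M\geq1$, then

\noindent (i) $R$ contains $\lesssim e/w^j+M^{j-1}$ of its edges;

\noindent (ii) if $R$ contains none of its edges, then $e\lesssim M^{j-1}w^j$.
\end{theorem}

\noindent{\bf Proof:} Put each element into $R$ independently with probability $1/w$. For any prescribed family of $n^{O(1)}$ sets $X$, Chernoff's bound gives, with positive probability, that $|X\cap R|\lesssim 1+|X|/w$ for all $X$, and $|X|\lesssim w$ for all $X$ disjoint from $R$. This is the case $j=1$. We continue by induction on $j$, applied to links. Altogether, it uses only $n^{O(1)}$ sets $X$.

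We may take $M=\max(1,|U|/w)$, where $U$ is the ground set. Write $e=\beta(Mw)^j$, and let $\beta_x(Mw)^{j-1}$ be the degree of $x$. Then $\beta_x\leq1$ and $\sum\beta_x=j\beta Mw$. For a power of two $\alpha\leq1$, the set of $x$ with $\alpha/2<\max(\beta_x,1/M)\leq\alpha$ has $O((\beta M+1)w/\alpha)$ elements. Hence $\lesssim(\beta M+1)/\alpha$ of them are in $R$, and each of these lies in $\lesssim\alpha M^{j-1}$ edges within $R$. Summing over $\alpha$ gives (i).

For (ii), note that $\beta_x\geq\beta/2$ for at least $\beta Mw/2$ elements $x$. Either $R$ misses this set, or it contains such an $x$ and no edge of its link. In both cases, $\beta\lesssim1/M$. \qed

\begin{theorem}
Let $\lambda,w\geq1$ and $0\leq c\leq1$, and let $\sigma$ be a generic simplex with $|H(\sigma)|\lesssim\lambda w$. Suppose that, for every $k'$, there are $\lesssim\lambda^{d-c}w^d$ vertices in $\sigma$ with $|F-k'|\leq w$.

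Then any set $X$ of vertices in $\sigma$ with $|F-k|\leq w$ can be covered by $\lesssim\lambda^{d-c}$ disjoint generic simplices in $\sigma$, each of which meets $X$ and is met by $\lesssim w$ hyperplanes. All but $\lesssim\lambda^{d-1}$ of them are {\em deep}, that is, at distance more than $3d^2w$ from $\partial\sigma$.
\end{theorem}

\noindent{\bf Proof:} Apply Theorem 2.3 to $H(\sigma)$, to the sets of hyperplanes whose signs differ at two given points, and, for all $m$, to the vertices in $\sigma$ with $|F-k|\leq m$ and to those within distance $m$ of $\partial\sigma$. The sample $R$ cuts $\sigma$ into simple polytopes of diameter $\lesssim w$. Subdivide them barycentrically. This produces a bounded number of simplices for each corner of a polytope, and each simplex is met by $\lesssim w$ hyperplanes.

There are $\lesssim\lambda^{d-1}$ corners on $\partial\sigma$. The other corners of the polytopes meeting $X$ are vertices of $R$ with $|F-k|\lesssim w$, so their number is $\lesssim\lambda^{d-c}$. Likewise, by Theorem 2.2, the polytopes within distance $\lesssim w$ of $\partial\sigma$ have $\lesssim\lambda^{d-1}$ corners.

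Contract the whole subdivision slightly toward a generic point of $\sigma$, so that no vertex of $H$ lies on the boundary of a simplex. Keep the simplices that meet $X$, and shrink and perturb them by a much smaller amount. \qed

\medskip
Two hyperplanes that cross can seldom be both close to, and both disjoint from, a third one.

\begin{theorem}
Consider an arrangement of at most $M\leq n$ hyperplanes in $\R^j$, $j\geq2$, and a $j$-polytope $Q$ with a bounded number of facets. Let $m\geq1$. Call a vertex $v\in Q$ {\em exceptional} if it lies on two hyperplanes $b,x$, and a third hyperplane $y$, which meets neither of them in $Q$, has a point in $Q$ at distance at most $m$ from $v$. The number of exceptional vertices is $\lesssim mM^{j-1/3}$.
\end{theorem}

\noindent{\bf Proof:} A {\em side} is the intersection of $Q$ with a closed half-space bounded by one of the hyperplanes. If two sides meet, then they meet on an edge of $Q$, because in dimension at least two a nonempty intersection of two half-spaces is unbounded.

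We use the standard range tree decomposition. Identify each edge with $[0,1]$. The trace of a side on it has one of four types: $\emptyset$, $[0,1]$, $[0,\alpha]$, or $[\alpha,1]$. Once the types on all edges are given, two sides either always meet, or are disjoint exactly when a bounded number of inequalities $\alpha<\alpha'$ hold. Replace the endpoints by their ranks, written in binary. Then $\alpha<\alpha'$ means that a common prefix is followed by 0 in $\alpha$ and by 1 in $\alpha'$. Fixing the types and the prefixes, we obtain pairs $(\mathcal A,\mathcal A')$ of families of sides with three properties. Every member of $\mathcal A$ is disjoint from every member of $\mathcal A'$. Every ordered pair of disjoint sides belongs to some $\mathcal A\times\mathcal A'$. Every side occurs in $\lesssim1$ of the pairs $(\mathcal A,\mathcal A')$.

Let $v,b,x,y$ be as in the statement. The side of $b$ that misses $y$ and the side of $y$ that misses $b$ are disjoint, so they belong to some $\mathcal A\times\mathcal A'$. No point of $y\cap Q$ lies in a member of $\mathcal A$. Hence $v$ lies in at most $m$ members of $\mathcal A$, and on the hyperplane bounding one of them. On the line cut out by the other $j-1$ hyperplanes through $v$, there are at most $2m$ such points. Thus each $\mathcal A$ accounts for at most $2mM^{j-1}$ vertices. Only $\lesssim M^{2/3}$ pairs have $|\mathcal A|>M^{1/3}$, and they account for $\lesssim mM^{j-1/3}$ vertices. The same holds with $x$ in place of $b$.

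In the remaining case, each $y$ leaves $\lesssim M^{1/3}$ choices for $b$ and for $x$. This gives $\lesssim M\cdot M^{2/3}\cdot M^{j-2}$ vertices. \qed

\medskip
Now let $S$ be an arrangement in $\R^d$, $d\geq2$, and let $\sigma$ be a convex set. Call $T\subseteq S$ {\em independent} if $[T]$ meets $\sigma$, and call an independent $d$-set a {\em basis}. An element $x$ is {\em surrounded} if there are a basis $B_0+x$ and, for every $b\in B_0$, a basis $B_b+x$ such that $-\nabla b\in\cone B_b+\R\nabla x$.

\begin{theorem}
Suppose that whenever $T+y$ and $T+b+x$ are independent, with distinct $y,b,x\notin T$, so is $T+y+b$ or $T+y+x$.

\noindent (i) If $x$ is surrounded, then the sets $\cone B+\R\nabla x$, taken over all bases $B+x$, cover $\R^d$.

\noindent (ii) If $X$ is a nonempty set of surrounded elements, then the cones of the bases cover $\cone X$.
\end{theorem}

\noindent{\bf Proof:} The assumption is the local form of the augmentation axiom, so the independent sets form a matroid [Sc03, Section 39.1]. Its rank is $d$. Let $\chi(h_1,\ldots,h_d)$ be the sign of $\det(\nabla h_1,\ldots,\nabla h_d)$ if the $h_i$ form a basis, and 0 otherwise. Call a list of signs {\em balanced} if it is all zero or contains both $+$ and $-$. For a $(d-2)$-tuple $T$ and elements $h_1,\ldots,h_4$, write $\chi_{ij}=\chi(T,h_i,h_j)$.

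We use the following fact [BLSWZ99, Theorem 3.6.2]. If an alternating sign function $\chi$ is nonzero exactly on the bases of a matroid, and all lists
\begin{equation}\label{three}
\chi_{12}\chi_{34},\quad-\chi_{13}\chi_{24},\quad\chi_{14}\chi_{23}
\end{equation}
are balanced, then $\chi$ is a chirotope. That is, for any $(d-1)$-tuple $B$ and any $y_0,\ldots,y_d$, the list
\begin{equation}\label{GP}
(-1)^i\chi(B,y_i)\,\chi(y_0,\ldots,y_{i-1},y_{i+1},\ldots,y_d),\qquad 0\leq i\leq d,
\end{equation}
is balanced.

To check \eqref{three}, we may assume that all elements are distinct. If no term vanishes, use the Pl\"ucker identity. The assumption of the theorem rules out exactly one nonzero term. By symmetry, it remains to consider the case when $\chi_{12}=0$ and the last two terms are nonzero. Then $h_2$ has a constant sign $s_2$ on $[T+h_1]\cap\sigma$, and $h_1$ has a constant sign $s_1$ on $[T+h_2]\cap\sigma$. For $i=3,4$, move along the line $[T+h_i]$ from its point on $h_1$ to its point on $h_2$. The changes of $h_1$ and $h_2$ have signs $s_1$ and $-s_2$. Thus $\chi_{1i}\chi_{2i}=-s_1s_2$ for both $i$, and \eqref{three} is balanced.

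We claim that
\begin{equation}\label{both}
\parbox{.82\textwidth}{if $x$ is surrounded, $B$ is an independent $(d-1)$-set, and $\chi(B,x)=0$, then $\chi(B,\cdot)$ takes both signs.}
\end{equation}
By augmentation, $\chi(B,b)\neq0$ for some $b\in B_0$. Apply \eqref{GP} to $(y_0,\ldots,y_d)=(b,B_b,x)$. The first term is nonzero and the last is zero. In the linear dependence among the $\nabla y_i$, the first $d$ coefficients have the same sign. By Cramer's rule, a term opposite to the first one therefore has $\chi(B,y_i)=-\chi(B,b)$. This proves \eqref{both}.

For (ii), let $U$ be the union of the cones of the bases, and suppose that $q\in\cone X\setminus U$. Walk straight from a generic point of $U$ to $q$. The last point of $U$ on the way lies in the relative interior of a facet $\cone B$ of one of the cones, and $q$ is strictly beyond the hyperplane spanned by $\nabla B$. So is $\nabla x$ for some $x\in X$. Either $B+x$ is a basis, or \eqref{both} applies. In both cases there is a basis $B+y$ with $\nabla y$ beyond this hyperplane. Its cone contains a further piece of the walk, a contradiction.

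For (i), make the same walk in the union of the sets $\cone B+\R\nabla x$. Each facet now corresponds to an independent $(d-1)$-set containing $x$, so \eqref{both} always applies. \qed

\section{Proof of Theorem}

We prove a stronger statement, which is suitable for induction on $d$. Let $1\leq r\leq n$, and let $\Delta$ be a $d$-simplex. We say that $H$ is {\em $r$-open} in $\Delta$ if some vector $z$ lies in the cones of at most $n^d/r$ vertices in $\Delta$. An acyclic arrangement is always $r$-open, with $z=-\xi$.

\begin{theorem}
If $H$ is $r$-open in $\Delta$, then for every $k$ the number of vertices in $\Delta$ with $|F-k|\leq n/r$ is $\lesssim n^dr^{-1/3}$.
\end{theorem}

To deduce the Theorem, choose coordinates so that $P$ spans no vertical hyperplane. Assign to $p\in P$ the function $p_1u_1+\dots+p_{d-1}u_{d-1}+u_d-p_d$. These functions form an acyclic arrangement, and the $k$-facets correspond to its vertices of level $k$ or $n-d-k$. Take $r=n$ and a large $\Delta$.

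Any bound of the kind in Theorem 3.1 has three immediate variants, which we use without comment. The simplex may be replaced by a polytope with a bounded number of facets. It is enough that $z$ lie in $\lesssim n^d/r$ cones. For $m\geq1$, the range $|F-k|\lesssim mn/r$ costs a factor $m$.

For $d=1$ the statement is easy. If $z=0$, there are at most $n/r$ vertices in $\Delta$. Otherwise, in a suitable direction, $F$ makes at most $n/r$ downward steps in $\Delta$, so $O(n/r)$ vertices lie in the given range.

Let $d\geq2$, and assume Theorem 3.1 in dimension $d-1$. Call $c\geq0$ {\em admissible} if the bound $\lesssim n^dr^{-c}$ holds. Since $r\leq n$, the admissible values form a closed interval containing 0. It is therefore enough to show that if $c<1/3$ is admissible, then so is a larger number. We do this first for the class of acyclic arrangements, and then in general. Steps 1 and 2 are common to both cases.

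Fix an admissible $c<1/3$, and put
$$\gamma=\tfrac13-c,\qquad a=\lceil(d+4)/\gamma\rceil,\qquad I=2^{d^3}+1,\qquad A=a^I,$$
$$J=2^{d^2+2}+3,\qquad \mu=1/\lceil A^J/\gamma\rceil,\qquad\tau=\mu/(2A^3).$$
For a given $\eps$, the desired bound is trivial unless $n$ is large and $r\geq n^\eps$. Thus we may assume that any quantity $\lesssim1$ is smaller than any fixed positive power of $r$. Ignoring the $O(n^{d-1})$ vertices on $\partial\Delta$, we may also assume that $\Delta$ is generic. Let $V$ be the set of vertices to be counted, and write $n_t=nr^{-t}$.

\medskip
\noindent{\bf Step 1. A tree of cells.} We construct a tree of generic simplices, called {\em cells}, with depths $t=0,\tau,2\tau,\ldots,1$. The root is $\Delta$. The cells of depth $t$ are disjoint, each is met by $\lesssim n_t$ hyperplanes, and each meets $V$. In particular, $|F-k|\lesssim n_t$ on them.

Let $\sigma$ have depth $t<1$. If $z$ lies in the cones of more than $n_t^dr^{-\tau}$ vertices in $\sigma$, we give $\sigma$ no children. Such cells contain $\lesssim n^dr^{\tau-1}$ vertices in total, which can be ignored. Otherwise, $H(\sigma)$ is $r^\tau$-open in $\sigma$. Since $c$ is admissible, Theorem 2.4 applies to $V\cap\sigma$ with $\lambda=r^\tau$ and $w=n_{t+\tau}$. The resulting simplices are the children of $\sigma$. Consequently,
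\begin{equation}\label{branch}
\text{a cell of depth $t$ has $\lesssim r^{(s-t)(d-c)}$ descendants of depth $s$.}
\end{equation}

A {\em leaf} is a cell of depth 1. The ancestor of a leaf $\omega$ at depth $t$ is denoted by $\omega_t$. A set of leaves is {\em negligible} if its size is $\lesssim r^{d-c-\kappa}$ for some $\kappa=\kappa(d,c)>0$. Such a set contains $\lesssim n^dr^{-c-\kappa}$ vertices. ``Almost every leaf'' means all leaves outside a negligible set.

By \eqref{branch}, it suffices to save a power of $r$ between any two depths. Namely, if in each cell of depth $t$ we single out $\lesssim r^{(s-t)(d-c)-\kappa}$ descendants of depth $s$, then the leaves below them are negligible. For example, for almost every leaf, all $\omega_t$ with $t>0$ are deep. As in Welzl's packing argument [W92], we have:
\begin{equation}\label{pack}
\parbox{.82\textwidth}{if a $j$-dimensional flat $[T]$ meets a deep cell of depth $t$, then it contains at least $n_t^j/j!$ vertices in the parent of this cell.}
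\end{equation}
Indeed, start in the cell and follow a generic ray in $[T]$. From each of its first $\lceil n_t\rceil$ crossings, repeat this within the hyperplane just crossed. The $j$ rounds cover a distance of at most $d(d+2)n_t$, so we never leave the parent.

For every depth $s$, in increasing order, choose a sample $R_s$ by Theorem 2.3 with $w=n_s$. Each hypergraph to which we apply that theorem is specified by the earlier samples and by a bounded number of cells, hyperplanes, levels, and vectors. Only $n^{O(1)}$ different hypergraphs arise in this way, so all can be prescribed in advance. A vertex of $R_s$ is called an {\em $s$-vertex}. Put $R_s(\sigma)=R_s\cap H(\sigma)$, so that $|R_s(\omega_t)|\lesssim r^{s-t}$ for $t\leq s$. From \eqref{pack} and Theorem 2.3(ii) we obtain:
\begin{equation}\label{svertex}
\parbox{.82\textwidth}{if $T\subseteq R_s$ and $[T]$ meets a deep cell of depth at most $s-d\tau$, then $[T]$ contains an $s$-vertex in the parent of this cell.}
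\end{equation}
Taking $T=\emptyset$, we see that for almost every leaf, $R_s(\omega_t)\neq\emptyset$ whenever $t<s-d\tau$.

\medskip
\noindent{\bf Step 2. Local convexity.}

\begin{lemma}
Almost every leaf $\omega$ has the following properties, for every depth $s$ and every multiple $\nu$ of $\tau$ with $d\tau<\nu\leq s/A$.

\noindent (i) For every $x\in R_s(\omega_{s-\nu})$, there is a family of at most $2^{d^2}$ $s$-vertices $[B+x]$ in $\omega_{s-A\nu}$ such that the sets $\cone B+\R\nabla x$ cover $\R^d$.

\noindent (ii) Every vector in $\cone R_s(\omega_{s-\nu})$ lies in the cone of an $s$-vertex in $\omega_{s-A\nu}$.
\end{lemma}

\noindent{\bf Proof:} Fix $s$ and $\nu$. For $0\leq i\leq I$, put $t_i=s-a^i\nu$, $\sigma_i=\omega_{t_i}$, and $M_i=r^{a^i\nu}$. Suppose that in every cell of depth $t_{i+1}$ we mark $\lesssim M_i^2M_{i+1}^{d-1/3}$ points. A cell has $\lesssim r^{d\tau}\leq M_i$ children. Hence the number of descendants of depth $t_i$ whose parent contains a marked point is
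$$\lesssim M_i^3M_{i+1}^{d-1/3}=M_i^{3-a\gamma}M_{i+1}^{d-c}\leq M_i^{-1}(M_{i+1}/M_i)^{d-c}.$$
So, for almost every leaf, the parent of $\sigma_i$ contains no marked point. We use this observation in two ways.

First let $i=0$. Call $x\in R_s(\sigma_1)$ {\em exposed} if some vector belongs to none of the sets $\cone B+\R\nabla x$, where $[B+x]$ is an $s$-vertex in $\sigma_1$. By Theorem 2.3(ii), this vector belongs to the corresponding sets for only $\lesssim n_{t_1}^{d-1}/M_1$ vertices of $H$ in $x\cap\sigma_1$. Restricting a function to $x$ amounts to taking its gradient modulo $\nabla x$. Thus the induction hypothesis applies on $x$, with $M_1$ in place of $r$. It shows that $\lesssim M_0^2n_{t_1}^{d-1}M_1^{-1/3}$ vertices in $x\cap\sigma_1$ satisfy $|F-k|\leq M_0^2n_s$. By Theorem 2.3(i), $\lesssim M_0^2M_1^{d-4/3}$ of them are $s$-vertices.

Mark these $s$-vertices for all of the $\lesssim M_1$ exposed hyperplanes. If an exposed hyperplane meets a deep cell $\sigma_0$, then by \eqref{svertex} the parent of $\sigma_0$ contains a marked point. Hence, for almost every leaf, no member of $R_s(\sigma_0)$ is exposed.

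Next let $1\leq i<I$. For each $T\subseteq R_s$ with $|T|\leq d-2$ and $Q=[T]\cap\sigma_{i+1}\neq\emptyset$, apply Theorem 2.5 to $Q$ and to the arrangement induced on $[T]$ by $R_s(\sigma_{i+1})$, with $m=M_i^2$. Mark the exceptional vertices. Their total number is $\lesssim M_i^2M_{i+1}^{d-1/3}$. It follows that, for almost every leaf, all $T\subseteq R_s$, and all distinct $y,b,x\in R_s\setminus T$,
\begin{equation}\label{exchange}
\parbox{.82\textwidth}{if $[T+y]$ and $[T+b+x]$ meet $\sigma_i$, then $[T+y+b]$ or $[T+y+x]$ meets $\sigma_{i+1}$.}
\end{equation}
Indeed, by \eqref{svertex}, the flat $[T+b+x]$ contains an $s$-vertex in the parent of $\sigma_i$. This parent is met by at most $M_i^2$ members of $R_s$. If \eqref{exchange} failed, the vertex would be marked.

Now let $X$ consist of at most $d$ members of $R_s(\sigma_0)$. None of them is exposed. Thus, using at most $d^2$ hyperplanes for each, we find a set $S\subseteq R_s$ with $|S|\leq d^2|X|$ in which all members of $X$ are surrounded with respect to $\sigma_1$. The family of sets $T\subseteq S$ for which $[T]$ meets $\sigma_i$ grows with $i$. Since $S$ has at most $2^{d^3}$ subsets, there is an $i$ with $1\leq i<I$ for which this family is the same for $\sigma_i$ and $\sigma_{i+1}$. By \eqref{exchange}, Theorem 2.6 applies to $S$ and $\sigma_i$. Taking $X=\{x\}$ gives (i), and Carath\'eodory's theorem gives (ii). \qed

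\medskip
\noindent{\bf Step 3. Comparing the samples.} In Steps 3 and 4, $H$ is acyclic. Multiply the functions by positive constants so that all gradients lie in the hyperplane $\Pi=\{q:q\cdot\xi=1\}$. Put
$$C_s(\sigma)=\conv\nabla R_s(\sigma)\subset\Pi.$$
The next proof uses the familiar fact that projection from an extreme point reduces the dimension of the problem (see, e.g., [LR19]).

\begin{lemma}
For almost every leaf $\omega$ and every positive multiple $s\leq1$ of $\mu$, we have $C_1(\omega_{1-A^2\tau})\subseteq C_s(\omega_{s-\mu})$.
\end{lemma}

\noindent{\bf Proof:} The case $s=1$ is trivial. Fix $s<1$ and a cell $\sigma$ of depth $s-\mu$. Let $E$ be the set of $x\in H(\sigma)$ with $\nabla x\notin C_s(\sigma)$. For $x\in E$, choose a vector $\xi_x\neq0$ which is orthogonal to $\nabla x$ and has positive scalar product with every point of $C_s(\sigma)$. The set
$$E_x=\{h\in H(\sigma):\nabla h\cdot\xi_x\leq0\}$$
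is contained in $E$, and so it misses $R_s$. Hence $|E_x|\lesssim n_s$.

Let $\sigma'\subseteq\sigma$ be a cell of depth $t$, let $t'>t$, and suppose that $|E_x\cap H(\sigma')|\lesssim n_{t'}$. After deleting $E_x$, the arrangement induced on $x$ by $H(\sigma')$ is acyclic. The deletion changes its levels by $\lesssim n_{t'}$ and removes $\lesssim n_{t'}n_t^{d-2}$ vertices. By the induction hypothesis, $x\cap\sigma'$ therefore contains $\lesssim r^\tau n_t^{d-1}r^{-(t'-t)/3}$ vertices with $|F-k|\lesssim n_{t'-\tau}$. By \eqref{pack}, and since a cell has $\lesssim r^{d\tau}$ children, the number of deep cells of depth $t'$ in $\sigma'$ that are met by $x$ is
\begin{equation}\label{few}
\lesssim r^{(d+1)\tau+(t'-t)(d-4/3)}.
\end{equation}

Put $\rho=2A^2\tau=\mu/A$. Call a cell of depth $t$ in $\sigma$ {\em clean} if it is met by at most $n_{t+\rho}$ members of $E$. If \eqref{few} holds for all $x\in E\cap H(\sigma')$, then summation shows that the number of deep cells of depth $t'$ in $\sigma'$ which are not clean is
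$$\lesssim\frac{|E\cap H(\sigma')|}{n_{t+\rho}}\cdot r^{(d+1)\tau-\gamma(t'-t)}\cdot r^{(t'-t)(d-c)}.$$
Apply this first with $\sigma'=\sigma$ and $t'=s$. The fraction is $\lesssim r^\rho$, and $\gamma\mu>\rho+(d+1)\tau$, so we save a power of $r$. Then apply it with a clean $\sigma'$ and $t'=t+\rho$, which is permitted because $E_x\subseteq E$. Now the fraction is at most 1, and $\gamma\rho>(d+1)\tau$, so again we save a power of $r$. Thus, for almost every leaf, the ancestors of depths $s,s+\rho,\ldots,1-\rho$ are all clean.

A clean cell of depth $1-\rho$ is met by $\lesssim1$ members of $E\cap R_1$, since $R_1$ was chosen after $R_s$. Apply \eqref{few} to each of them, with $t=1-\rho$ and $t'=1-\rho/2$. We conclude that, for almost every leaf, no member of $E\cap R_1$ meets $\omega_{1-\rho/2}$. This is the required inclusion. \qed

\medskip
\noindent{\bf Step 4. The acyclic case.} We show that the set of all leaves is negligible. Taking the scalar product with $\xi$, we see that for $q\in\Pi$,
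\begin{equation}\label{tent}
-q\in\cone B+\R\nabla x\quad\Longrightarrow\quad\nabla x\in\conv(\nabla B\cup\{q\}).
\end{equation}

{\it Stabbing the convex hulls by few lines.} Fix a point $o\in\Pi$ different from all gradients. Use Lemma 3.2(i) with $s=1$ and $\nu=A\tau$. It lets almost every leaf $\omega$ choose a pair $(B,x)$ such that $[B+x]$ is a 1-vertex in $\omega_{1-A^2\tau}$ and $\nabla x\in\conv(\nabla B\cup\{o\})$. Call $x$ a {\em partner} of $B$ if some leaf chooses $(B,x)$. In this case, the line through $o$ and $\nabla x$ meets $\conv\nabla B$.

There are $\lesssim r^{d-1}$ sets $B$, and each pair is chosen by $\lesssim r^{dA^2\tau}\leq r^{\gamma/4}$ leaves. Hence, for almost every leaf, $B$ has at least $r^{1-c-\gamma/2}$ partners. Since $|R_1|\lesssim r$, a random choice gives $\lesssim r^{c+\gamma/2}$ members of $R_1$ that include a partner of each such $B$. We obtain $\lesssim r^{c+\gamma/2}$ lines in $\Pi$, such that almost every leaf $\omega$ can be assigned one of them, $\ell(\omega)$, which meets $C_1(\omega_{1-A^2\tau})$. Orient each line arbitrarily.

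Let $\Omega$ be the set of leaves that have all the properties established so far for almost every leaf. Suppose, for a contradiction, that $|\Omega|>r^{d-c-\tau}$.

{\it Choosing a scale.} For each multiple $t$ of $\mu$ in $[0,1]$, divide $\Omega$ into classes according to the pair $(\omega_t,\ell(\omega))$. By the pigeonhole principle, there are powers of two $\alpha_t$ and a set $\Omega'\subseteq\Omega$ with $|\Omega'|\gtrsim|\Omega|$ such that, for every $t$, each member of $\Omega'$ lies in a class of size in $[\alpha_t,2\alpha_t)$. The pairs $(\omega_t,\ell(\omega))$ with $\omega\in\Omega'$ will be called {\em $t$-pairs}. Put $L_t=r^{(1-t)(d-c)}/\alpha_t$. Then
\begin{equation}\label{labels}
\parbox{.82\textwidth}{each cell of depth $t$ occurs in $\lesssim L_t$ $t$-pairs, and the total number of $t$-pairs is $\gtrsim r^{t(d-c)-\tau}L_t$.}
\end{equation}
Comparing this with the numbers of cells and lines, we get $L_t\lesssim r^{c+\gamma/2+\tau}$. Also, $L_1=1$.

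Choose $s$ to maximize $L_sr^{s/3}$. Then $r^{1/3}\lesssim r^{c+\gamma/2+\tau+s/3}$, so $s>\gamma\geq A^J\mu$. Moreover,
\begin{equation}\label{rate}
L_t\leq r^{(s-t)/3}L_s\qquad\text{for all }t.
\end{equation}

{\it Finding a segment for each $s$-pair.} Consider an $s$-pair $(\omega_s,\ell)$. By Lemma 3.3, the line $\ell$ meets each of the increasing convex sets $C_s(\omega_{s-A^j\mu})$, $1\leq j\leq J$. Let $q_j$ be its last point in the $j$-th set, so that $q_1\leq\dots\leq q_J$ along $\ell$.

Pick $p\in R_s(\omega_{s-\mu})$, and take the $s$-vertices $[B+p]$ in $\omega_{s-A\mu}$ given by Lemma 3.2(i). For each of them, the points $q\in\ell$ with $-q\in\cone B+\R\nabla p$ form a closed interval. These intervals cover $\ell$ and have at most $2^{d^2+1}$ endpoints. So one of the disjoint open segments $(q_j,q_{j+2})$, $j=1,3,\ldots,J-2$, contains no endpoint. By \eqref{tent}, we can therefore attach to our $s$-pair a triple $(p,B,j)$ with $[B+p]\in\omega_{s-A\mu}$ and
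\begin{equation}\label{segment}
\nabla p\in\conv(\nabla B\cup\{q\})\qquad\text{for all }q\in[q_j,q_{j+2}].
\end{equation}
Keep only the $s$-pairs with the most frequent value of $j$. Put
$$t=s-A^{j+2}\mu,\qquad\lambda=r^{s-t},\qquad N=\lambda^{1/A}=r^{A^{j+1}\mu}.$$

{\it Double counting.} Group the remaining $s$-pairs according to $(\omega_t,\ell,B)$. By \eqref{labels} and \eqref{rate}, the number of groups is
$$\lesssim r^{t(d-c)}L_t\lambda^{d-1}\leq r^{t(d-c)}L_s\lambda^{d-2/3}.$$
Let $Z$ be the number of ordered couples $\pi=(\omega_s,\ell)$, $\pi'=(\omega'_s,\ell)$ from the same group with $q'_j\leq q_j$, where primes refer to $\pi'$. By \eqref{labels} and the Cauchy--Schwarz inequality,
\begin{equation}\label{lower}
Z\gtrsim\frac{(r^{s(d-c)-\tau}L_s)^2}{r^{t(d-c)}L_s\lambda^{d-2/3}}=r^{t(d-c)}L_s\,\lambda^{d+2\gamma}r^{-2\tau}.
\end{equation}

The point $q_{j+2}$ depends only on $\omega_t$ and $\ell$. Hence every such couple satisfies $q_j\in[q'_j,q'_{j+2}]$. Applying \eqref{segment} to $\pi'$, we find that
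$$\nabla p'\in\conv(\nabla B\cup\{q_j\})\subseteq C_s(\omega_{s-A^j\mu}).$$
By Lemma 3.2(ii), $\nabla p'$ lies in the cone of an $s$-vertex $v\in\omega_{s-A^{j+1}\mu}$. This vertex has $|F(v)-k|\lesssim Nn_s$.

We now count the couples a second time. There are $\lesssim r^{t(d-c)}$ choices for $\omega_t$, and then $\lesssim\lambda$ choices for $p'$. By Theorem 2.1, applied to $H(\omega_t)$, there are $\lesssim Nn_sn_t^{d-1}$ vertices in $\omega_t$ with $|F-k|\lesssim Nn_s$ whose cones contain $\nabla p'$. By Theorem 2.3(i), this leaves $\lesssim N\lambda^{d-1}$ choices for $v$. The vertex $v$ determines $\omega_{s-A^{j+1}\mu}$, so there are $\lesssim N^d$ choices for $\omega_s$, and then $\lesssim L_s$ choices for $\ell$. Now $\pi$, and with it $B$, is known. The vertex $[B+p']$ determines $\omega'_{s-A\mu}$, which leaves $\lesssim N^d$ choices for $\pi'$. Altogether,
$$Z\lesssim r^{t(d-c)}L_s\,\lambda^dN^{2d+1}.$$

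Together with \eqref{lower}, this gives $N^{2\gamma A}\lesssim N^{2d+1}r^{2\tau}\leq N^{2d+2}$. That is impossible, because $\gamma A\geq d+4$. Thus $\Omega$ is negligible, and a number larger than $c$ is admissible. This proves Theorem 3.1 for acyclic arrangements in dimension $d$.

\medskip
\noindent{\bf Step 5. The general case.} Let $c<1/3$ be admissible for all $r$-open arrangements, and carry out Steps 1 and 2. By Theorem 2.3(i), the vector $z$ lies in the cones of $\lesssim r^{d-1}$ 1-vertices in $\Delta$. For almost every leaf $\omega$, none of them is in $\omega_{1-A^2\tau}$. By Lemma 3.2(ii), we then have $z\notin\cone R_1(\sigma)$, where $\sigma=\omega_{1-A\tau}$.

Thus there is a vector $\xi\neq0$ with $\nabla h\cdot\xi\geq0$ for all $h\in R_1(\sigma)$. By Theorem 2.3(ii) and general position, only $\lesssim n_1$ members of $H(\sigma)$ have $\nabla h\cdot\xi\leq0$. Deleting them leaves an acyclic arrangement, changes the levels by $\lesssim n_1$, and removes $\lesssim n_1n_{1-A\tau}^{d-1}$ vertices. The acyclic case now gives $|V\cap\sigma|\lesssim n_{1-A\tau}^d\,r^{-A\tau/3}$.

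By \eqref{branch}, all these cells $\sigma$ together contain $\lesssim n^dr^{-c-\gamma A\tau}$ points of $V$. The leaves outside them are negligible. Hence a number larger than $c$ is admissible, and Theorem 3.1 follows. \qed

\medskip
We obtained the Theorem by setting $r=n$. The choice $r=n/m$ bounds $m$ consecutive levels at once. Furthermore, recall that a {\em $k$-set} of $P$ is a $k$-element subset that can be cut off by a hyperplane. It is known that a bound $O(n^{d-c})$ for halving hyperplanes implies the bound $O(n^{\lfloor d/2\rfloor}k^{\lceil d/2\rceil-c})$ for $k$-sets [AACS98], [M02, Theorem 11.1.1]. We arrive at the following statement.

\begin{theorem}
Fix $d\geq2$ and $\eps>0$, and let $P$ be a set of $n$ points in general position in $\R^d$.

\noindent (i) The total number of $k$-facets of $P$, over any $m$ consecutive values of $k$, is $O(m^{1/3}n^{d-1/3+\eps})$.

\noindent (ii) For $1\leq k\leq n/2$, the number of $k$-sets of $P$ is $O(n^{\lfloor d/2\rfloor}k^{\lceil d/2\rceil-1/3+\eps})$.
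\end{theorem}

\begin{thebibliography}{BLSWZ99}

\bibitem[AACS98]{AACS98} P. K. Agarwal, B. Aronov, T. M. Chan, and M. Sharir, On levels in arrangements of lines, segments, planes, and triangles, {\it Discrete Comput. Geom.} 19 (1998), 315--331.

\bibitem[ABFK92]{ABFK92} N. Alon, I. B\'ar\'any, Z. F\"uredi, and D. Kleitman, Point selections and weak $\eps$-nets for convex hulls, {\it Combin. Probab. Comput.} 1 (1992), 189--200.

\bibitem[BFL90]{BFL90} I. B\'ar\'any, Z. F\"uredi, and L. Lov\'asz, On the number of halving planes, {\it Combinatorica} 10 (1990), 175--183.

\bibitem[BLSWZ99]{BLSWZ99} A. Bj\"orner, M. Las Vergnas, B. Sturmfels, N. White, and G. M. Ziegler, {\it Oriented Matroids}, 2nd ed., Cambridge University Press, 1999.

\bibitem[CS89]{CS89} K. L. Clarkson and P. W. Shor, Applications of random sampling in computational geometry, II, {\it Discrete Comput. Geom.} 4 (1989), 387--421.

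\bibitem[D98]{D98} T. K. Dey, Improved bounds for planar $k$-sets and related problems, {\it Discrete Comput. Geom.} 19 (1998), 373--382.

\bibitem[ESS93]{ESS93} H. Edelsbrunner, R. Seidel, and M. Sharir, On the zone theorem for hyperplane arrangements, {\it SIAM J. Comput.} 22 (1993), 418--429.

\bibitem[EVW97]{EVW97} H. Edelsbrunner, P. Valtr, and E. Welzl, Cutting dense point sets in half, {\it Discrete Comput. Geom.} 17 (1997), 243--255.

\bibitem[LR19]{LR19} B. Leroux and L. Rademacher, Algebraic $k$-sets and generally neighborly embeddings, arXiv:1912.03875.

\bibitem[L71]{L71} L. Lov\'asz, On the number of halving lines, {\it Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.} 14 (1971), 107--108.

\bibitem[M02]{M02} J. Matou\v sek, {\it Lectures on Discrete Geometry}, Springer, 2002.

\bibitem[O26]{O26} OpenAI, A power saving for planar halving lines, preprint, 2026, github.com/openai/math.

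\bibitem[P98]{P98} J. Pach, A Tverberg-type result on multicolored simplices, {\it Comput. Geom.} 10 (1998), 71--76.

\bibitem[R24]{R24} N. Rubin, Improved bounds for point selections and halving hyperplanes in higher dimensions, {\it Proc. SODA 2024}, 4464--4501; arXiv:2403.00412.

\bibitem[Sc03]{Sc03} A. Schrijver, {\it Combinatorial Optimization: Polyhedra and Efficiency}, Springer, 2003.

\bibitem[Sh11]{Sh11} M. Sharir, An improved bound for $k$-sets in four dimensions, {\it Combin. Probab. Comput.} 20 (2011), 119--129.

\bibitem[SST01]{SST01} M. Sharir, S. Smorodinsky, and G. Tardos, An improved bound for $k$-sets in three dimensions, {\it Discrete Comput. Geom.} 26 (2001), 195--204.

\bibitem[T01]{T01} G. T\'oth, Point sets with many $k$-sets, {\it Discrete Comput. Geom.} 26 (2001), 187--194.

\bibitem[W92]{W92} E. Welzl, On spanning trees with low crossing numbers, {\it Lecture Notes in Comput. Sci.} 594, Springer, 1992, 233--249.

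\bibitem[ZV92]{ZV92} R. T. \v Zivaljevi\'c and S. T. Vre\'cica, The colored Tverberg's problem and complexes of injective functions, {\it J. Combin. Theory Ser. A} 61 (1992), 309--318.

\end{thebibliography}

\end{document}
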